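\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\jb}[1]{\langle #1\rangle}
\title[Embeddings with singular characteristics]
{Smooth local isometric embeddings\\ with singular characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct smooth local isometric embeddings in dimension $n(n+1)/2$
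when the real characteristic variety is singular. For $n=4,5$ and
metrics of any signature, a Gauss-compatible second fundamental form
can be prescribed if its characteristic polynomial is irreducible and
its real singular points are nodes. This includes general data in
dimension five. For $n=3$ we obtain embeddings into $\R^6$ near points
where $R$ and $\nabla R$ both vanish, provided one sectional curvature
has a nondegenerate Hessian. The linear estimate allows trapped
bicharacteristics and loses a small fixed fraction of the derivatives.
The unrestricted three-dimensional problem is not settled.
\end{abstract}
\maketitle

\section{Introduction}

Analytic metrics in dimension $n$ embed locally and isometrically in
dimension $N=n(n+1)/2$, by Janet and Cartan \cite{Janet,Cartan} and,
in indefinite signature, by Friedman \cite{Friedman}. Long
\cite[Theorem~1.1]{Long} proved this for smooth Riemannian metrics
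when $n=4$, with any prescribed second fundamental form whose real
characteristic variety is nonsingular. We allow that variety to have
double points. Put $r=N-n$. Admissible data are defined at the end of
this section.

\begin{theorem}\label{thm:main}
Let $n=4$ or $5$, and let $g$ be a smooth metric of any signature near
$0\in\R^n$, with $dg(0)=0$. Equip $\R^N=\R^n\oplus\R^r$ with the sum
of $g(0)$ and the Euclidean form. For every admissible $B$ satisfying
the Gauss equation at zero there is a smooth local isometric embedding
$F$ of $g$ with
\[
 F(0)=0,\qquad DF(0)=(I_n,0)^T,\qquad D^2F(0)=(0,B).
\]
The admissible data contain a nonempty Zariski-open set, and they
realize every algebraic curvature tensor. In particular, every smooth
Lorentzian four-manifold embeds locally in ten-dimensional Minkowski
space.
\end{theorem}

\begin{theorem}\label{thm:three}
Let $g$ be a smooth Riemannian metric on a three-manifold, with $R=0$
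and $\nabla R=0$ at a point $o$. Suppose there is a tangent plane
$\Pi=\operatorname{span}(v,w)$ at $o$ on which the quadratic form
\[
 \kappa_\Pi(y)=(\nabla^2_{y,y}R)(v,w,v,w),\qquad y\in\Pi,
\]
is nondegenerate. Then a neighborhood of $o$ has a smooth isometric
embedding into $\R^6$. The hypothesis fails only on a cone of
dimension at most $8$ in the $27$-dimensional space of possible
tensors $\nabla^2R(o)$.
\end{theorem}

Bryant, Griffiths and Yang \cite{BGY} showed that the characteristic
variety of general data is nonsingular for $n=4$. Han and Khuri
\cite{HanKhuri} found real singular points on open sets of data for
each $n\ge5$, so a regularity hypothesis cannot cover general data in
dimension five. Yang and Wang \cite{YangWang} treat Riemannian metrics
with $n\ge5$. We know their preprint only from the account in
\cite{Long}, and we claim no priority for bare existence in the
Riemannian case $n=5$.

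In dimension three, smooth embeddings were known when $R(o)\ne0$
\cite{NakamuraMaeda,GoodmanYang,CCSWY} and, by Poole \cite{Poole},
when $R(o)=0$ and $\nabla R(o)\ne0$. Theorem~\ref{thm:three} concerns
the next order and applies, for instance, to $e^{2|x|^4}|dx|^2$ at the
origin. Its hypothesis resembles that of Khuri's finite-regularity
theorem for surfaces \cite{Khuri}. Unrestricted smooth existence fails
for surfaces \cite{OpenAI}. The statement one would most like, that
every smooth three-dimensional metric embeds locally in $\R^6$, is
neither proved nor disproved here. Nor do we prescribe all independent
data when $n=4$.

At the relevant double points the Hamilton field vanishes, so the
linearization is not of real principal type. We choose the jets of the
embedding to give each such point an unstable direction. We then
commute the equation with defining functions of the invariant
manifolds, as Dyatlov \cite{Dyatlov} and Hintz \cite{Hintz} do for
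normally hyperbolic trapping. Commuting many times, in the manner of
module regularity \cite{HMV}, overcomes an arbitrary subprincipal
term. The resulting loss is proportional to the Sobolev index, a
situation considered for Nash--Moser iteration in \cite{LZ}; we give
a direct iteration. From \cite{Long} we use the Gram support theorem,
and only to solve the Gauss equation.

Our notation follows \cite{Long}. Thus
$\gamma(u)_{ij}=\langle\partial_iu,\partial_ju\rangle$, the product
$\xi\odot X$ is the symmetric part of $\xi\otimes X$, and
$B=(B_1,\dots,B_r)$ is a tuple of independent elements of $\Sym_n$.
The Gauss equation is
\[
 R_{ijkl}=\mathcal G(B)_{ijkl}:=B_{ik}\cdot B_{jl}-B_{il}\cdot B_{jk}.
\]
If $Q_1,\dots,Q_n$ is a basis of the annihilator of the $B_a$ for the
pairing $Q:B=\operatorname{tr}(QB)$, then $M_B(\xi)$ is the matrix with
rows $Q_i\xi$, and $p_B=\det M_B$. The data are \emph{regular} if
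$dp_B(\xi)\ne0$ for all real $\xi\ne0$. We call them \emph{admissible}
if they are regular, or if both of the following hold:
\begin{enumerate}
\item $p_B$ is irreducible over $\C$ and has finitely many singular
points in $\R P^{n-1}$;
\item at each of these points, either $M_B$ has corank one or the
Hessian of $p_B$ has rank at least three.
\end{enumerate}
For $n=4$ this admits every $B$ whose complex quartic surface has only
ordinary double points.

\section{Formal solutions with escaping characteristics}

Write $B\varepsilon=\sum\varepsilon_aB_a$ and
\[
 \sigma_B(\xi)(X,\varepsilon)=\xi\odot X-B\varepsilon .
\]
The square matrix $\sigma_B$ has the same corank as $M_B$, and its
determinant is a nonzero constant times $p_B$. Its cokernel at $\xi$
consists of the $T\in\operatorname{span}(Q_i)$ with $T\xi=0$. For
$\xi\ne0$, a kernel vector is determined by $\varepsilon$.

A \emph{reference map} with data $B$ is a smooth map $u_0=(x+f,b)$ near
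zero such that $f=O(|x|^3)$, $b=\frac12B(x,x)+O(|x|^3)$, and
$\gamma(u_0)-g$ vanishes to infinite order at zero. Subscripts on
$f,b,g$ denote homogeneous Taylor terms.

\begin{lemma}\label{lem:formal}
Let $B$ satisfy the Gauss equation, with $p_B\not\equiv0$.
\begin{enumerate}
\item[(a)] The map $\mathcal G$ is a submersion at $B$.
\item[(b)] The terms $b_3$ of reference maps with data $B$ form a
nonempty affine space $\mathcal A$, which contains $0$ if $g_3=0$.
If $\sigma_B(\zeta)(X,\varepsilon)=0$ over $\C$, the real and imaginary
parts of $\varepsilon(\zeta\cdot x)^3$ are directions in $\mathcal A$.
\item[(c)] Each such $u_0$ lies in a family $u^z$ of reference maps with
data $z$, continuous into $C^\infty$, for $z$ near $B$ in the Gauss
fiber.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $p_B(\partial)$ maps homogeneous polynomials of degree
$k+n$ onto those of degree $k$. Using $\adj M_B(\partial)$, we see that
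every homogeneous symmetric tensor of degree $k$ has the form
\begin{equation}\label{eq:onto}
 \sym\partial X-Bb_k,\qquad \deg X=k+1 .
\end{equation}
The degree-two part of $\gamma(u_0)=g$ is
$2\sym\partial(g(0)f_3)=g_2-\gamma(b_2)$. It is solvable, linearly in
the right side, exactly when that side has zero linearized curvature.
Since $\gamma(b_2)$ has linearized curvature $\mathcal G(B)$, this is
the Gauss equation; see \cite[Section~4]{Long} or
\cite[Lemma~2.1]{HanKhuri}. The variation of $\gamma(b_2)$ along
$\dot b_2$ is $-2B\dot b_2$ modulo a symmetrized gradient, so
\eqref{eq:onto} with $k=2$ proves (a).

For $k\ge3$ put $X=g(0)f_{k+1}+\partial b_2\cdot b_k$. The degree-$k$
equation prescribes \eqref{eq:onto} in terms of $g_k$ and the preceding
coefficients; for $k=3$ it reads $\sym\partial X-Bb_3=g_3/2$.
Induction and Borel's lemma give (b), the plane wave being paired with
$X(\zeta\cdot x)^4/4$. For (c), correct the coefficients of $u_0$ in
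each degree by a right inverse of \eqref{eq:onto} depending smoothly on
$z$, and apply Borel's lemma with a compact parameter.
\end{proof}

In a suitable orthonormal normal frame, the normal forms of $u_0$ at
$x$ are
\begin{equation}\label{eq:Bx}
 B(x)=B+\partial^2b_3(x)+O(|x|^2).
\end{equation}
Put $p(x,\xi)=\det\sigma_{B(x)}(\xi)$. We say that $p$, or $u_0$, is
\emph{escaping} if only finitely many unit covectors $\xi_0$ satisfy
$\partial_\xi p(0,\xi_0)=0$, and each of them has one of two properties:
\begin{enumerate}
\item[(E1)] $\partial_xp(0,\xi_0)\notin\R\xi_0$;
\item[(E2)] $\partial_xp(0,\xi_0)=0$, and the linearization of $H_p$ at
$(0,\xi_0)$ has an eigenvalue off the imaginary axis.
\end{enumerate}
Both properties survive multiplication of $p$ by a nonvanishing
function. The first is a real principal type condition, as in
\cite{GoodmanYang,Poole}.

\begin{theorem}\label{thm:jets}
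For $n=4,5$, all admissible Gauss-compatible data have an escaping
reference map.
\end{theorem}

\begin{proof}
There is nothing to check for regular data. Otherwise $p_B$ is
irreducible, and each real singular point $\xi_0$ has corank one or
two, since the Hessian vanishes at points of higher corank.

Suppose the corank is one, with kernel vector $(X_0,\varepsilon_0)$ and
cokernel vector $T$. By \eqref{eq:Bx}, adding
$\varepsilon(\zeta\cdot x)^3$ to $b_3$ changes $\partial_xp(0,\xi_0)$ by
a nonzero constant times
$(\varepsilon\cdot\varepsilon_0)\,T(\zeta,\zeta)\,\zeta$. Take a general
complex zero $\zeta$ of $p_B$ near $\xi_0$. Its kernel vector is close
to $(X_0,\varepsilon_0)$, so $\varepsilon\cdot\varepsilon_0\ne0$.
Also $\zeta\notin\C\xi_0$, and $T(\zeta,\zeta)\ne0$ because $p_B$ is
irreducible of degree greater than two. Hence (E1) fails at $\xi_0$
only on a proper affine subspace of $\mathcal A$.

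Suppose next that the corank is two. Choose real bases
$(X_j,\varepsilon_j)$ of the kernel and $T_i$ of the cokernel, and put
\[
 A(\omega)_{ij}=T_i(\omega,X_j),\qquad
 \alpha(\omega)_i=T_i(\omega,\omega).
\]
These descend to $V=\C^n/\C\xi_0$. Taking a Schur complement shows that
$p(x,\xi_0+\omega)$ vanishes to second order, with quadratic part
proportional to
\begin{equation}\label{eq:schur}
 \det\bigl(A(\omega)_{ij}-T_i:\partial^2b_3(x)\varepsilon_j\bigr).
\end{equation}
Thus the quadratic form $\det A$ has rank at least three and is
irreducible.

We claim that $\adj A(\omega)\,\alpha(\omega)$ does not vanish
identically on the cone $\det A=0$. If it did, then
$\alpha=A\theta$ with $\theta:V\to\C^2$ linear. Setting
$E\omega=\omega-\sum\theta_j(\omega)X_j$ and polarizing, we would get
\begin{equation}\label{eq:skew}
 T_i(E\omega,\omega')+T_i(\omega,E\omega')=0 .
\end{equation}
The map $E$ preserves $V_0=\operatorname{span}(X_1,X_2)$ and induces the
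identity on $V/V_0$. For each nontrivial combination $X$ of $X_1,X_2$,
the functionals $T_1(X,\cdot)$ and $T_2(X,\cdot)$ are independent;
otherwise $A$ would have a zero entry in suitable bases, and $\det A$
would factor. In particular $\dim V_0=2$.

Suppose $E|_{V_0}$ has an eigenvalue $\lambda\ne-1$, with eigenvector
$X$. By \eqref{eq:skew} both functionals annihilate the image of
$E+\lambda$. The kernel of $E+\lambda$ therefore has dimension at least
two, and it lies in $V_0$. So $E=-\lambda$ on $V_0$ and $\lambda=0$.
Then all entries of $A$ annihilate $\operatorname{im}E$, which has
codimension two. If instead $-1$ is the only eigenvalue on $V_0$,
then \eqref{eq:skew} forces $T_i=0$ on $V_0\times V_0$, and $A$ factors
through $V/V_0$, of dimension $n-3\le2$. In either case $\det A$ has
rank at most two. This contradiction proves the claim.

For a smooth zero $\zeta$ of $p_B$ with kernel vector $(X,\varepsilon)$,
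define
\[
 \beta_j=\varepsilon_j\cdot\varepsilon,\qquad
 \ell_\zeta(\omega)=\beta^T\adj A(\omega)\,\alpha(\zeta).
\]
The determinant on real $2\times2$ matrices has signature $(2,2)$, so
$\det A$ is indefinite and the real smooth points of its cone are
Zariski dense there. Choose one, $\omega_*$, with
$k=\adj A(\omega_*)\alpha(\omega_*)\ne0$. The vector $k$ spans
$\ker A(\omega_*)$. The implicit function theorem gives real smooth
zeros $\zeta(s)=\xi_0+s\omega_*+O(s^2)$ of $p_B$, for small $s\ne0$.
Pairing $\zeta\odot X=B\varepsilon$ with the $T_i$ shows that their
normalized kernel vectors tend to $\sum k_j(X_j,\varepsilon_j)$.
Therefore
\[
 s^{-3}\ell_{\zeta(s)}(\zeta(s))\longrightarrow
 \Bigl|\sum k_j\varepsilon_j\Bigr|^2>0 .
\]
On the irreducible hypersurface $p_B=0$, a column of
$\adj\sigma_B(\zeta)$ gives a polynomial kernel vector that is
generically nonzero. So $\ell_\zeta(\zeta)\ne0$ holds on a nonempty
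Zariski-open set. Since the hypersurface has real smooth points, they
are Zariski dense in it. One real $\zeta$ thus satisfies
$\ell_\zeta(\zeta)\ne0$ for all the corank-two points at once.

Add $\lambda\varepsilon(\zeta\cdot x)^3/6$ to a fixed element of
$\mathcal A$, and put $y=\lambda x$. As $\lambda\to\infty$, the form
\eqref{eq:schur} tends to
\[
 \det\bigl(A(\omega)-(\zeta\cdot y)\alpha(\zeta)\beta^T\bigr)
 =\det A(\omega)-(\zeta\cdot y)\,\ell_\zeta(\omega).
\]
Its Hamilton equations include $\dot\omega=\ell_\zeta(\omega)\zeta$, so
$\ell_\zeta(\zeta)$ is a nonzero real eigenvalue. The rescaling of $x$
only multiplies eigenvalues by $\lambda$. Hence (E2) holds at all
corank-two points for a nonempty open set of $b_3\in\mathcal A$. Choose
$b_3$ in this set and outside the finitely many affine subspaces found
above.
\end{proof}

\begin{theorem}\label{thm:jets-three}
Under the hypothesis of Theorem~\ref{thm:three}, there is an escaping
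reference map.
\end{theorem}

\begin{proof}
Take normal coordinates associated with a basis $e_1,e_2,e_3$, not
necessarily orthonormal. Then $g=g(0)+O(|x|^4)$. The data
$B_a=dx_a^2$ satisfy $\mathcal G(B)=0$, and $p_B$ is a multiple of
$\xi_1\xi_2\xi_3$. By Lemma~\ref{lem:formal} we may take $b_3=0$, so
$B(x)=B+O(|x|^2)$. The Gauss equation at $x$ gives
\[
 R_{1213}(x)=B_{11}\cdot B_{23}-B_{13}\cdot B_{12}
 =(B_1(x))_{23}+O(|x|^4).
\]
Consider $\xi=(1,\omega_2,\omega_3)$ and $X_1=1$. The five entries of
$\sigma_{B(x)}(\xi)(X,\varepsilon)$ other than the $23$ entry vanish when,
to first order, $\varepsilon=(1,0,0)$, $X_2=-\omega_2$ and
$X_3=-\omega_3$. Substitution in the $23$ entry shows that $p$ is a
nonvanishing factor times
\[
 \omega_2\omega_3+R_{1213}(x)+O\bigl((|x|+|\omega|)^3\bigr).
\]
Put $q_{jk}=(\nabla^2_{e_j,e_k}R)(e_1,e_2,e_1,e_3)$. On $x_1=0$ the
linearized Hamilton equations are
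$\ddot x_2=-q_{23}x_2-q_{33}x_3$ and
$\ddot x_3=-q_{22}x_2-q_{23}x_3$. Their eigenvalues satisfy
$\mu^2=-q_{23}\pm\sqrt{q_{22}q_{33}}$. So (E2) holds at $\pm dx_1$ if
\begin{equation}\label{eq:node}
 q_{22}q_{33}<0,\qquad\text{or}\qquad
 q_{22}q_{33}\ge0\ \text{ and }\ q_{23}<\sqrt{q_{22}q_{33}} .
\end{equation}
The other singular points give the cyclic permutations of this
condition.

These three conditions define an open set of triples $(e_1,e_2,e_3)$.
It is enough to satisfy them with a triple in $\Pi$ and then perturb it
to a basis. If $[\cdot,\cdot]$ is the determinant on $\Pi$ in the basis
$v,w$, such a triple has
\[
 q_{jk}=\kappa_\Pi(e_j,e_k)\,[e_1,e_2]\,[e_1,e_3].
\]
When $\kappa_\Pi$ is definite, any pairwise independent triple works,
since $q_{22}q_{33}>q_{23}^2$. When it is indefinite, take $e_2,e_3$ in
one component of $\{\kappa_\Pi<0\}$ and $e_1$ in $\{\kappa_\Pi>0\}$.
The first alternative in \eqref{eq:node} holds at $dx_2$ and $dx_3$.
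The line $\R e_1$ misses the component, so $[e_1,e_2][e_1,e_3]>0$. Also
$\kappa_\Pi(e_2,e_3)<0$. Thus $q_{23}<0<q_{22}q_{33}$ at $dx_1$.
\end{proof}

\section{A fixed-domain inverse with proportional loss}

Let $L_c=\sum M^j(x)\partial_j+M^0(x)$ be a real $n\times n$ system on
$\R^n$, $n\ge3$, with coefficients $c=(M^0,\dots,M^n)$. Put
$M(x,\xi)=\sum_{j\ge1}M^j\xi_j$. We write $\|\cdot\|_s$ for the norm of
$H^s(\R^n)$, and call a function \emph{$\Lambda$-limited} if its Fourier
transform is supported in $|\xi|\le\Lambda$.

\begin{proposition}\label{prop:inverse}
Let $c_0$ be smooth and constant outside a compact set, with $\det M$
escaping. There are a ball $\Omega$ about zero, an integer $d$, and a
neighborhood $\mathcal U$ of $c_0$ in the uniform $C^d$ norm with the
following property. Given $m\in100\mathbb N$ and $A>0$, there are $C$
and $\Lambda_0$ such that, if $\Lambda\ge\Lambda_0$ and
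$c\in\mathcal U$ is $\Lambda$-limited with $\|c\|_{C^{d+m/10}}\le A$,
then each $f\in H^\infty$ admits $X$ with
\begin{equation}\label{eq:inverse}
 L_cX=f\ \text{ on }\Omega,\qquad
 \bigl\|\jb{D}^{-d-m/100}\jb{D/\Lambda}^mX\bigr\|_0
 \le C\bigl\|\jb{D/\Lambda}^mf\bigr\|_0 .
\end{equation}
\end{proposition}

\begin{proof}
Put $q=\det M/|\xi|^{n-1}$. Implicit constants may depend on $m$ and
$A$, but not on $c$ or $\Lambda$. Until the last two steps, we use only
that $c$ is close to $c_0$ in $C^{35}$.

\emph{Reduction to a scalar principal part.}
Let $S^j=S^j_{7/8,1/8}$, with operator classes $\Psi^j$. We use their
calculus and the sharp G\r{a}rding inequality
\cite[Chapter~18]{Hormander}. Let $f$ be homogeneous of degree $j$ in
$\xi$ and bounded in $C^{30}(\R^n\times S^{n-1})$. As in the
paradifferential calculus \cite{Bony}, define $f^\sharp$ by smoothing
$f$ at frequency $2^{l/8}$ on the $l$th dyadic shell, using a kernel
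with vanishing higher moments. Mollifier estimates give the following
facts. We have $f^\sharp\in S^j$ and $f^\sharp-f=O(|\xi|^{j-3})$. The
derivatives $\partial_x^\alpha\partial_\xi^\beta f^\sharp$ lie in
$S^{j-|\beta|}$ for $|\alpha|+|\beta|\le3$. Finally, $\sharp$ commutes
with products and first derivatives up to symbols three orders lower.
Products of such operators therefore have the classical two-term
expansion, with a remainder two orders lower.

Let $\mathcal L$ be $L_c^*$ with its coefficients smoothed in $x$ by
this rule, using Fourier cutoffs. Let
$J=\Op\bigl(i(\adj M^T/|\xi|^{n-1})^\sharp\bigr)$. Then
$J\mathcal L=P+K_0$, where $P$ is the self-adjoint part of the scalar
operator $\Op(q^\sharp)$. The matrix $K_0\in\Psi^0$ has symbol bounded
at infinity by a constant $C_0$ independent of $c$. For $a,m\ge0$ put
$w(\xi)=\jb{\xi}^a\jb{\xi/\Lambda}^{-m}$. These weights satisfy symbol
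estimates uniformly in $\Lambda\ge1$, and
$|\nabla\log w|\le(a+m)/|\xi|$. Hence
\begin{equation}\label{eq:K}
\begin{gathered}
 w(D)J\mathcal Lw(D)^{-1}=P+K,\qquad K\in\Psi^0,\\
 |K(x,\xi)|\le C_0+(a+m)\,|\partial_xq|/|\xi|+O(|\xi|^{-1/2}).
\end{gathered}
\end{equation}

At each point $\xi_0$ of type (E2), Lemma~\ref{lem:manifolds} supplies a
conic neighborhood $\mathcal O$ of $(0,\xi_0)$ and a constant
$\kappa>0$. Fix an integer $k_0\ge2$ with $0.99\,k_0\kappa\ge C_0+3$ for
all these points. Put $k=k_0+m/100$, and let $a$ be $0$ or $k_0$. For
$T\in C_c^\infty(B_\varrho)$, with $\varrho$ chosen below, set
\[
 U=w(D)T,\qquad G=(P+K)U,\qquad \mathcal N=\|G\|_{k/2}+\|U\|_{-1}.
\]
We first prove
\begin{equation}\label{eq:apriori}
 \|U\|_0\lesssim\mathcal N .
\end{equation}
Call a term negligible if each of its Sobolev norms is
$\lesssim\|U\|_{-1}$. By pseudolocality, $U$ is negligible outside any
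fixed neighborhood of $\overline B_\varrho$.

\emph{Away from the stationary points.}
For each $\xi_0$ of type (E2) choose a conic cutoff $\chi(\xi)$, equal
to one near $\xi_0$, with $\{0\}\times\supp\chi\subset\mathcal O$. Take
their supports disjoint. Let $\Sigma\subset S^{n-1}$ be a compact set
without (E2) points whose interior contains $\supp(1-\sum\chi)$.

For $c=c_0$, consider the flow induced by $H_q$ on $\R^n\times S^{n-1}$.
The trajectory through $(0,\xi_1)$, $\xi_1\in\Sigma$, leaves $\{x=0\}$ at
arbitrarily small positive times. Otherwise $\partial_\xi q$ would
vanish along a segment. The direction of $\xi$ would then stay in a
finite set and be constant, contrary to (E1). Choose flow-box
coordinates $(t,y)$ centered at $(0,\xi_1)$, and a small $\tau>0$ with
$x\ne0$ at $(\tau,0)$. Put $\phi=t+\epsilon-|y|^2/\epsilon$. For small
$\epsilon$ the set $\{\phi\ge0,\ t\le\tau\}$ is compact in the box, and
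$x\ne0$ on its end $t\ge\tau-\epsilon$. On this set $H_q\phi\ge1/2$ for
all $c$ near $c_0$.

Finitely many sets $\{\phi>\epsilon/2,\ t<\tau-\epsilon\}$ cover
$\{0\}\times\Sigma$. Fix $\varrho$ so small that they cover
$\overline B_{2\varrho}\times\Sigma$, that all the ends lie outside
$B_{3\varrho}$, and that
$\overline B_{2\varrho}\times\supp\chi\subset\mathcal O$.

In one box, let $\psi(t)$ equal one for $t\le\tau-\epsilon$ and zero for
$t\ge\tau$. Let $\Theta(y)=e^{\nu y-1/y}$ for $y>0$, and $\Theta(y)=0$
otherwise. For $0<\epsilon'<\epsilon/2$ put
$e=|\xi|^s\psi\,\Theta(\phi-\epsilon')$ and $E=\Op(e)$. Since
$\Theta'\ge\nu\Theta$, we have $H_{q^\sharp}e\ge(\nu/4-C|s|)e$ over
$B_{3\varrho}$ for large $\xi$. Self-adjointness of $P$ gives
\[
 \operatorname{Im}\langle EG,EU\rangle
 =\operatorname{Im}\langle[E,P]U,EU\rangle
  +\operatorname{Im}\langle EKU,EU\rangle ,
\]
and $[E,P]$ has leading symbol $iH_{q^\sharp}e$. Take $\nu$ large enough
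to absorb $K$. The sharp G\r{a}rding inequality yields
\[
 \|EU\|_0\lesssim\|G\|_s+\|E'U\|_{-3/8}+\|U\|_{-1},
\]
where $E'$ is defined like $E$ with a smaller $\epsilon'$. Start at
$s=k/2$ and iterate until $s\le-1$. We obtain
\begin{equation}\label{eq:away}
 \|E_0U\|_{k/2}\lesssim\mathcal N
\end{equation}
for bounded families of $E_0\in\Psi^0$ microsupported in
$\R^n\times\Sigma$.

\emph{At a stationary point.}
Put $U_1=\chi(D)U$ and $G_1=(P+K)U_1$. Applying \eqref{eq:away} to the
commutator with $\chi(D)$ gives $\|G_1\|_{k/2}\lesssim\mathcal N$.
Moreover $U_1$ is negligible microlocally outside $\mathcal O$.
Lemma~\ref{lem:manifolds} provides real vector symbols $z^\pm$ of degree
$1/2$ and matrices $C^\pm$ of degree zero such that, on $\mathcal O$,
\begin{equation}\label{eq:z}
 H_qz^\pm=C^\pm z^\pm,\quad \pm\sym C^\pm\ge\kappa,\quad
 |\{z^+_1,z^-_1\}|\gtrsim1,\quad |\partial_xq|\le\kappa|\xi|/100 .
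\end{equation}
Extend them by cutoffs, and let $Z_i^\pm$ be the self-adjoint part of
$\Op((z_i^\pm)^\sharp)$. Fix a sign and omit it. Then
$[Z_i,\Psi^j]\subset\Psi^{j-1/4}$ and, microlocally on $\mathcal O$,
\[
 [Z_i,P]=i\sum_j\Op(C_{ij}^\sharp)Z_j\pmod{\Psi^{-1/4}} .
\]
For a word $I=(i_1,\dots,i_j)$ let $Z_I=Z_{i_1}\cdots Z_{i_j}$, and put
$V=(Z_IU_1)_{|I|=k}$. Commute $Z_I$ with $P+K$ and move all coefficients
to the left. Up to negligible terms, this gives
\begin{equation}\label{eq:commuted}
 \bigl(P+K+i\Op(\mathcal C^\sharp)\bigr)V
 =(Z_IG_1)_{|I|=k}+\sum_{|I'|<k}R_{I'}Z_{I'}U_1,
 \qquad R_{I'}\in\Psi^{-1/4}.
\end{equation}
Here $\mathcal C$ is the sum of the $k$ copies of $C^\pm$ acting on the
separate indices, so $\pm\sym\mathcal C\ge k\kappa$. By \eqref{eq:K},
\eqref{eq:z} and the choice of $k$, this exceeds $|K|+2$ on $\mathcal O$
for large $\xi$. Pair \eqref{eq:commuted} with $V$ and take imaginary
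parts. G\r{a}rding's inequality gives
\[
 \|V\|_0\lesssim\mathcal N+\sum_{|I|\le k}\|Z_IU_1\|_{-1/4}.
\]

Let $\mu_j^\pm=(\sum_{|I|=j}\|Z^\pm_IU_1\|_0^2)^{1/2}$, so that
$\mu_0=\|U_1\|_0$. Self-adjointness gives
$\mu_j^2\lesssim\mu_{j-1}\mu_{j+1}$, and hence
$\mu_j\lesssim\mu_0^{1-j/k}\mu_k^{j/k}$. Sobolev interpolation gives
$\|Z_IU_1\|_{-1/4}\le\epsilon\|Z_IU_1\|_0+C_\epsilon\|U\|_{-1}$. Therefore,
for every $\epsilon>0$,
\[
 \mu_k^++\mu_k^-\le\epsilon\mu_0+C_\epsilon\mathcal N .
\]
On the other hand, $i[Z_1^+,Z_1^-]$ is elliptic of order zero on
$\mathcal O$. So
\[
 \mu_0^2\lesssim\mu_1^+\mu_1^-+\|U\|_{-1}^2
 \lesssim\mu_0^{2-2/k}(\mu_k^+\mu_k^-)^{1/k}+\|U\|_{-1}^2,
\]
and $\mu_0\lesssim\mu_k^++\mu_k^-+\|U\|_{-1}$. Taking $\epsilon$ small
gives $\mu_0\lesssim\mathcal N$. With \eqref{eq:away}, this proves
\eqref{eq:apriori}.

\emph{Removing the smoothing.}
Put $d=6k_0+40$, and shrink $\mathcal U$ to a bounded subset of $C^d$.
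The operator $L_c^*-\mathcal L$ is a sum over pairs $l\ge j/8-O(1)$ of
terms in which the $l$th dyadic block of a coefficient multiplies at
most one derivative of the $j$th block of $T$. That coefficient block is
$O(2^{-l(6k+30)})$. It shifts frequencies by at most
$\min(2^{l+1},\Lambda)$, and so changes $w\jb{\xi}^{k/2}$ by a factor
$O(2^{l(a+k/2)})$. Since $(6k+30-a-k/2)/8\ge k/2+3$, summation gives
$\|w(D)(L_c^*-\mathcal L)T\|_{k/2}\lesssim\|w(D)T\|_{-1}$. Thus
\begin{equation}\label{eq:weighted}
 \|w(D)T\|_0\lesssim\|w(D)L_c^*T\|_{k/2}+\|w(D)T\|_{-1}.
\end{equation}
For $a=m=0$ this holds for all $c\in\mathcal U$, with no restriction on
the spectrum. If $T$ is supported in a sufficiently small ball, the
last term can then be absorbed. Fix $\Omega$ with closure in that ball.
By mollification,
\begin{equation}\label{eq:low}
 \|T\|_0\lesssim\|L_c^*T\|_{k_0/2}
 \qquad(T\in H^{k_0},\ \supp T\subset\overline\Omega,\ c\in\mathcal U).
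\end{equation}

\emph{Removing the compact term.}
Now take $a=k_0$. We claim that the last term of \eqref{eq:weighted} can
be dropped for $T\in C_c^\infty(\Omega)$ and large $\Lambda$. If not,
there are $\Lambda_j\to\infty$, $c_j$ and $T_j$ with
$\|w_j(D)T_j\|_0=1$ and $\|w_j(D)L_{c_j}^*T_j\|_{k/2}\to0$. The $T_j$
are bounded in $H^{a-m}$ and have bounded support. Along a subsequence,
$\widehat T_j\to\widehat T$ locally uniformly and $c_j\to c$ locally in
$C^{d-1}$. Fatou's lemma gives $T\in H^{k_0}$. By \eqref{eq:weighted},
$\|w_j(D)T_j\|_{-1}$ is bounded below, so $T\ne0$.

Let $\varphi$ be a Schwartz function with compact spectrum. For large
$j$ the functions $L_{c_j}\varphi$ are $2\Lambda_j$-limited, and they
converge to $L_c\varphi$ in $L^2$. The truncations of $T_j$ to
$|\xi|\le2\Lambda_j$ are bounded in $L^2$ and converge weakly to $T$.
Hence $L_c^*T=0$. Applying \eqref{eq:low} to $T$ with the coefficients
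$c_j$ and passing to the limit gives $T=0$, a contradiction.

The Hahn--Banach theorem now produces $X$ with $L_cX=f$ on $\Omega$ and
$\|w(D)^{-1}X\|_{-k/2}\lesssim\|w(D)^{-1}f\|_0$. Since
$a+k/2\le d+m/100$, this implies \eqref{eq:inverse}. For real $f$, take
the real part of $X$.
\end{proof}

\section{Realization of escaping reference maps}

\begin{theorem}\label{thm:realization}
Let $n\ge3$, and let $u_0$ be an escaping reference map for a smooth
metric $g$ of any signature. Then $g$ has a smooth local isometric
embedding into $\R^N$ with the same two-jet at zero as $u_0$.
\end{theorem}

\begin{proof}
We use the reduction of \cite{BGY}. For $u$ near $u_0$, let $\Gamma$ be
the Christoffel symbols of $\gamma(u)$, let $B_u$ be the normal forms,
and let $Q_u$ be a basis of their annihilator. If
$X_i=\langle\partial_iu,v\rangle$ and $v^\perp$ is the normal part of
$v$, then
\[
 \tfrac12D\gamma_uv=\sym\partial X-\Gamma X-B_uv^\perp .
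\]
Put $L_uX=Q_u:(\sym\partial X-\Gamma X)$. Given $X$ and $h$, define
$v=\mathcal R_u(X,h)$ by requiring $B_uv^\perp$ to be the orthogonal
projection of $\sym\partial X-\Gamma X-h/2$ onto the span of $B_u$. Then
\begin{equation}\label{eq:reconstruct}
 D\gamma_u\mathcal R_u(X,h)-h
 =\mathcal E_u\bigl(L_uX-\tfrac12Q_u:h\bigr)
\end{equation}
for a matrix $\mathcal E_u$. The map $\mathcal R_u$ is linear in
$X,\partial X,h$. All coefficients are smooth functions of
$(\partial u,\partial^2u)$. Cut off the deviation of these arguments
from their value for $u_0$ at zero, so that the coefficients are defined
on $\R^n$. Apply Proposition~\ref{prop:inverse} to $L_{u_0}$, and shrink
$\Omega$ to lie where the cutoff is one.

Let $u^z$ be the family of Lemma~\ref{lem:formal}, with $z$ in a small
closed coordinate ball $\mathcal Z$ about $B$ in the Gauss fiber. For a
cutoff $\vartheta$ equal to one near zero, put
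\[
 g^z=\gamma(u^z)+\vartheta(x/\rho)\bigl(g-\gamma(u^z)\bigr).
\]
As $\rho\to0$, the difference $g^z-\gamma(u^z)$ tends to zero in
$C^\infty$, uniformly in $z$. All constants below are independent of $z$
and $\rho$. Fix a large $s_0\in100\mathbb N$, depending on $d$ and $n$.
Choose $\mathcal Z$ and $\epsilon_0\le1$ so small that the coefficients
of $L_{u^z+y}$ lie in $\mathcal U$, at a fixed distance from its
complement, whenever $\|y\|_{s_0/2}\le\epsilon_0$.

\emph{One step.}
Let $s\ge s_0$ be a multiple of $100$, let $A\ge1$, and let $\Lambda$
exceed a threshold $\Lambda(s,A)$. Suppose $y^z$ is a continuous family
of $\Lambda$-limited functions with
\begin{equation}\label{eq:state}
 \|y^z\|_{s_0/2}\le\epsilon_0,\quad \|y^z\|_{s/2}\le A,\quad
 \|g^z-\gamma(u^z+y^z)\|_{L^2(\Omega)}\le\Lambda^{-s}.
\end{equation}
Put $\Lambda'=\Lambda^{9/8}$. We construct a continuous family of
$\Lambda'$-limited functions $v^z$ with
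\begin{equation}\label{eq:step}
 \|v^z\|_{s/2+50}\le\Lambda^{-1},\qquad
 \|g^z-\gamma(u^z+y^z+v^z)\|_{L^2(\Omega)}\le(\Lambda')^{-s-100}.
\end{equation}
In exponents, $O(1)$ denotes a number depending only on $d$ and $n$.

Fix $z$, put $u=u^z+y^z$, and let $h$ be the Stein extension
\cite{Stein} of $g^z-\gamma(u)$ from $\Omega$. Then
$\|h\|_0\lesssim\Lambda^{-s}$ and $\|h\|_j\lesssim_j\Lambda^j$ for all
$j$. With $m=2s$, interpolation between the orders $0$ and $sm$ gives
\[
 \|\jb{D/\Lambda}^mh\|_0\lesssim\Lambda^{1-s}.
\]
Let $S_\mu$ be a smooth Fourier cutoff to $|\xi|\le\mu$, equal to one on
$|\xi|\le\mu/2$. The coefficients of $L_u,Q_u,\mathcal R_u$ are bounded
in $C^{s/2-n-2}$. Applying $S_\Lambda$ changes them by
$O(\Lambda^{-s/2+O(1)})$ in $C^1$. The smoothed coefficients $c$ of
$L_u$ satisfy the hypotheses of Proposition~\ref{prop:inverse}, because
$d+m/10\le s/2-n-2$. Solve $L_cX=\frac12(S_\Lambda Q_u):h$ on $\Omega$ by
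that proposition. By Bernstein's inequality the right side obeys the
same weighted bound as $h$, so
\[
 \|\jb{D}^{-d-s/50}\jb{D/\Lambda}^{2s}X\|_0\lesssim\Lambda^{1-s}.
\]
Put $X'=S_{\Lambda'/2}X$ and $h'=S_{\Lambda'/2}h$. Define $v$ as
$\mathcal R_u(X',h')$, with the smoothed coefficients. Then $v$ is
$\Lambda'$-limited, and
\begin{align*}
 \|X'\|_j+\|h'\|_j+\|v\|_j&\lesssim\Lambda^{j-0.98s+O(1)}
 \qquad(0\le j\le s),\\
 \|X-X'\|_1+\|h-h'\|_0&\lesssim\Lambda^{-1.22s+O(1)} .
\end{align*}
The second line uses $1+\frac14-\frac98\cdot\frac1{50}>1.22$. Smoothing
the coefficients contributes errors $O(\Lambda^{-1.48s+O(1)})$. Hence
\eqref{eq:reconstruct} yields
\[
 \|D\gamma_uv-(g^z-\gamma(u))\|_{L^2(\Omega)}
 \lesssim\Lambda^{-1.22s+O(1)} .
\]
The same $v$ satisfies this bound, with twice the constant, for nearby
parameters. All the conditions on $v$ are convex, so a partition of
unity on $\mathcal Z$ gives a continuous family satisfying them. The
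remaining error is $\gamma(v)$, whose $L^2$ norm is
$O(\Lambda^{-1.96s+O(1)})$. Since $1.22>9/8$, we obtain \eqref{eq:step}
when $s_0$ and $\Lambda(s,A)$ are large.

\emph{Iteration.}
Put $\Lambda_{j+1}=\Lambda_j^{9/8}$, with $\Lambda_0\ge\Lambda(s_0,1)$ and
$\sum\Lambda_j^{-1}\le\epsilon_0$. Choose $\rho$ so that
\eqref{eq:state} holds for $y=0$, $s=s_0$ and $\Lambda=\Lambda_0$. Repeat
the step with a fixed $s$. By \eqref{eq:step}, the iterates stay below a
fixed bound $A'$ in $H^{s/2+50}$. Once $\Lambda_j\ge\Lambda(s+100,A')$,
replace $(s,A)$ by $(s+100,A')$ and continue. The later increments are
summable in that norm too, so the bound $A'$ can be kept. Thus
$s\to\infty$, and the corrections converge in every Sobolev space,
uniformly in $z$. The limit $F^z=u^z+y^z$ is smooth and continuous in
$z$, and it induces $g$ near zero. By increasing $\Lambda_0$ we make
$y^z$ as small as we wish in $C^2$.

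\emph{The two-jet.}
Compose $F^z$ with an ambient isometry, close to the identity and
continuous in $z$, that restores the standard point and frame at zero.
As $dg(0)=0$, the Hessian becomes $(0,\Phi(z))$, where $\Phi(z)$ lies in
the Gauss fiber. The map $\Phi$ is continuous and uniformly close to the
identity of $\mathcal Z$. By Brouwer's theorem, $\Phi(z)=B$ for some $z$.
The corresponding immersion is an embedding near zero.
\end{proof}

\section{Geometric consequences}

\subsection{Dimensions four and five}
Theorems~\ref{thm:jets} and \ref{thm:realization} give the prescription
assertion of Theorem~\ref{thm:main}.

For fixed $\xi\ne0$, the linear map taking $(Q_1,\dots,Q_n)$ to the matrix
with rows $Q_i\xi$ is onto. By parametric transversality, for $(Q_i)$ in a
nonempty Zariski-open set, $M_B$ is transverse on $\C^n\setminus0$ to every
rank stratum. Then the points of corank one are smooth. The stratum of
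corank $j$ has codimension $j^2$. So for $n=4$ there are no other
points, and for $n=5$ there are finitely many projective points of
corank two, each with Hessian of rank four. A reducible hypersurface
would have a singular set of positive dimension. Hence general data are
admissible. This property depends only on $W=\operatorname{span}B$.

By \cite[Theorem~2.1]{Long}, for $n\ge4$ there is an $r$-dimensional
$W_0\subset\Sym_n$ such that the linear Gauss map sends $\Sym^2W_0$ onto
the algebraic curvature tensors and annihilates a positive definite
tensor. Both properties pass to nearby subspaces: transport the tensor
and subtract a small lift of its curvature. Take a nearby admissible
$W$. Lift $R_g(0)$ to $\Sym^2W$ and add a large multiple of the positive
flat tensor. The result is $\sum B_a\otimes B_a$ for a basis $B$ of $W$.
The signature of $g$ does not enter the Gauss equation, so this
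completes the proof of Theorem~\ref{thm:main}.

\subsection{Dimension three}
The embedding in Theorem~\ref{thm:three} comes from
Theorems~\ref{thm:jets-three} and \ref{thm:realization}. It remains to
bound the exceptional cone.

When $R$ and $\nabla R$ vanish at $o$, the tensor $\nabla^2R(o)$ corresponds to
a divergence-free quadratic Einstein tensor. These form a space of
dimension $36-9=27$. With $\nu=v\times w$, regard $\kappa_\Pi(y)$ as an
element $H$ of bidegree $(2,2)$ in $\C[y,\nu]/(y\cdot\nu)$. It determines
the quartic term of $g$ in normal coordinates, and hence $\nabla^2R(o)$. If
every $\kappa_\Pi$ is degenerate, then over the field $\C(\nu)$ the binary
form $H$ is a scalar times a square. The coordinate ring of a quadric of
rank six is factorial. So $H=c(\nu)\ell^2$, where $\ell$ has bidegree
$(1,0)$ and $c$ is quadratic, or $\ell$ has bidegree $(1,1)$ and $c$ is
constant. These families have dimensions $3+6-1=8$ and $9-1=8$.

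Together with \cite{NakamuraMaeda,Poole}, this confines a possible
three-dimensional counterexample to points where $R=0$, $\nabla R=0$,
and $\nabla^2R$ lies in this cone.

\appendix

\section{Uniform invariant manifolds}

\begin{lemma}\label{lem:manifolds}
Let $\xi_0$ be of type \textup{(E2)} for $c_0$. There are $\kappa>0$ and
a conic neighborhood $\mathcal O$ of $(0,\xi_0)$ such that, for every $c$
close to $c_0$ in $C^{35}$, there are homogeneous $z^\pm$ and $C^\pm$
satisfying \eqref{eq:z} with uniform constants. On the unit sphere they
are uniformly bounded in $C^{31}$ and $C^{30}$, respectively.
\end{lemma}

\begin{proof}
We follow the usual proof of the center manifold theorem
\cite{Lanford}. Let $Y_c$ be the field induced by $H_q$ on
$\R^n\times S^{n-1}$. For $c=c_0$ it vanishes at $(0,\xi_0)$, and its
linearization $\mathsf A$ is that of $H_q$ modulo the radial vector,
which lies in the kernel. Write the local coordinates as $(y_+,y_0)$,
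where $y_+$ is the component in the generalized eigenspaces with
positive real part and $y_0$ is the complementary spectral component.
For suitable inner products, $\sym\mathsf A_+\ge3\kappa>0$ and
$\sym\mathsf A_0\le\epsilon$, where $\epsilon$ is as small as we wish
and $\kappa$ is independent of it. Dilate a small neighborhood to unit
size and cut off the nonlinear part. For $c$ near $c_0$ we then have
$Y_c=\mathsf Ay+\mathsf N(y)$ with $\|\mathsf N\|_{C^{33}}\le\epsilon$. We
do not need $\mathsf N(0)=0$.

For $h$ in the unit ball of $C^{32}$, let $y(t)$ solve
$\dot y=\mathsf A_0y+\mathsf N_0(h(y),y)$ with $y(0)=y_0$, and put
\[
 (\mathcal Th)(y_0)=-\int_0^\infty e^{-t\mathsf A_+}\,
 \mathsf N_+\bigl(h(y(t)),y(t)\bigr)\,dt .
\]
The derivatives of $y(t)$ in $y_0$ up to order $32$ grow at most like
$e^{C\epsilon t}$, while $\|e^{-t\mathsf A_+}\|\le e^{-3\kappa t}$. So
$\|\mathcal Th\|_{C^{32}}=O(\epsilon)$, and $\mathcal T$ is a contraction in
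$C^0$. Its iterates converge to a fixed point $h$ with
$\|h\|_{C^{31}}=O(\epsilon)$, whose graph is invariant. For
$\varphi^+=y_+-h(y_0)$, Taylor's formula gives
$Y_c\varphi^+=(\mathsf A_++O(\epsilon))\varphi^+$, with a $C^{30}$
coefficient. Reversing time gives $\varphi^-$.

Undo the dilation, both in the variables and in the values of
$\varphi^\pm$, and put $z^\pm=|\xi|^{1/2}\varphi^\pm$. Since
$\partial_xq(0,\xi_0)=0$ for $c_0$, we may shrink $\mathcal O$ and the
neighborhood of $c_0$ until $|\partial_xq|\le\kappa|\xi|/100$. The factor
$|\xi|^{1/2}$ then changes the coefficient by at most $\kappa/200$, which
proves the first two relations in \eqref{eq:z}. Finally, the stable and
unstable spaces of the linearization of $H_q$ are symplectically dual,
and both are symplectically orthogonal to the center space. The matrix
of Poisson brackets of the linear coordinates $y_+$ and $y_-$ is
therefore invertible. As $\varphi^\pm$ is small and $C^1$-close to
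$y_\pm$, some bracket $\{z_i^+,z_j^-\}$ is bounded away from zero on
$\mathcal O$. Relabel so that $i=j=1$.
\end{proof}

\section*{Declaration of AI use}
This manuscript was written by an AI model.

\end{document}
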